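\documentclass[12pt,reqno]{amsart}
\usepackage[a4paper,margin=2.6cm]{geometry}
\usepackage{amssymb,mathtools}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\renewcommand\thetheorem{\thesection.\Alph{theorem}}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{assumption}[definition]{Assumption}
\newtheorem{notation}[definition]{Notation}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\Sp}{\mathbb S^2}
\newcommand{\Ac}{\mathcal A}
\newcommand{\Ec}{\mathcal E}
\newcommand{\Hc}{\mathcal H}
\newcommand{\Pc}{\mathcal P}
\newcommand{\Rc}{\mathcal R}
\newcommand{\Xc}{\mathcal X}
\newcommand{\ve}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\tp}{\tilde\varphi}
\newcommand{\wh}{\widehat}
\newcommand{\jm}{\langle m\rangle}
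\newcommand{\jo}{\langle \omega,m\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Waves at the Cauchy horizon of Kerr--AdS black holes]
{Boundedness of waves at the Cauchy horizon of almost every Kerr--anti-de Sitter black hole}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Outside a Kerr--anti-de Sitter black hole, waves can run along the conformal boundary for exponentially long times, like the whispering gallery modes of an optical cavity. Kehle showed that these modes may resonate with the rotation of the Cauchy horizon and make the conformal scalar field blow up there. This occurs for a Baire-generic set of parameters below the Hawking--Reall bound. He conjectured that for Lebesgue-almost all parameters every solution stays bounded.

We prove this conjecture. For every value of the rotation parameter, and for all masses outside a set of Hausdorff dimension zero, all solutions are bounded in the black hole interior and extend continuously to the Cauchy horizon. The set of parameter pairs admitting an unbounded solution has Hausdorff dimension exactly one. The proof compares the open exterior with a self-adjoint Schr\"odinger operator on a bounded interval. At the frequency selected by the Cauchy horizon, all eigenvalues of this operator turn out to decrease with the mass.
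\end{abstract}
\maketitle

{\small\setcounter{tocdepth}{1}\tableofcontents}

\section*{Introduction}

\subsection*{Motivation}
A rotating black hole contains a Cauchy horizon, beyond which initial data no longer determine the spacetime. The strong cosmic censorship conjecture predicts that perturbations become singular there. The linear model of its $C^0$ formulation asks whether scalar waves become unbounded at this horizon.

When the cosmological constant $\Lambda$ is zero or positive, waves stay bounded \cite{Fra20,Hin17,HV17}. For $\Lambda=0$ there is a nonlinear counterpart \cite{DL17}. These proofs use the decay of waves outside the black hole. When $\Lambda<0$ and the conformal boundary is reflecting, this decay is only logarithmic \cite{HS13,HS14}. It is slowed down by \emph{whispering gallery modes} [WGM], which have a large azimuthal number $m$ and are trapped between the boundary and a potential barrier.

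Waves are nevertheless bounded inside non-rotating charged black holes with $\Lambda<0$ \cite{Keh20}. Rotation changes the picture. The interior amplifies the frequency $\omega_-m$, where $\omega_-$ is the angular velocity of the Cauchy horizon, and WGM frequencies can come arbitrarily close to it. \textsc{Kehle} \cite{Keh22} considered the conformal wave equation on Kerr--anti-de Sitter [Kerr--AdS] black holes below the Hawking--Reall bound, and arrived at two statements.
\begin{enumerate}
\item \emph{Theorem.} For a Baire-generic but Lebesgue-null set of parameters, solutions with generic smooth data blow up at the Cauchy horizon.
\item \emph{Conjecture.} For a set of parameters of full Lebesgue measure, all solutions with smooth data remain bounded at the Cauchy horizon.
\end{enumerate}
To our knowledge the conjecture has remained open, and boundedness of all solutions was not known for any rotating member of the family. We prove it here, in a stronger form.

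\subsection*{Investigation framework}
Our method comes from the work of \textsc{Balac}, \textsc{Dauge} and \textsc{Moitier} \cite{BDM} on optical micro-disks. They read the radial equation as a Schr\"odinger equation with semiclassical parameter $1/m$, and sort the situations by the shape of the effective potential. They observe that the real quasi-resonances of the open cavity belong to a self-adjoint problem on a bounded domain, and they pass to true resonances by the theorems of \cite{TZ98,Ste99}.

On Kerr--AdS, the effective potential has at the conformal boundary a half-quadratic well, as in case \textsc{(b)} of \cite{BDM}. We use the comparison between the open and the self-adjoint problems in the reverse direction: if the self-adjoint problem has no eigenvalue near zero, then the open problem has a polynomially bounded inverse. The proof has three steps.
\begin{enumerate}
\item Set the frequency to $\omega_-m$ and vary the mass $M$ at fixed rotation parameter $a$. The radial and angular principal parts then move in the same direction. Every eigenvalue of the self-adjoint problem decreases at a speed at least $cm^2$, so small divisors are rare.
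\item For the remaining parameters, the Fourier transform of a wave on the event horizon is H\"older continuous near $\omega_-m$, with constants that are summable in $m$.
\item The interior acts as a principal value integral at $\omega_-m$, which H\"older continuity controls.
\end{enumerate}
The monotonicity in the first step is the main new point. It holds for all angular and radial indices at once. We therefore need no uniform description of the WGM frequencies, which would be delicate near the top of the barrier.

\subsection*{Connection with literature}
The resonance between exterior trapping and interior scattering, and its interpretation as a small divisor problem, are due to \cite{Keh22}. That paper also varies the parameters, in order to create resonances for a selected family of modes. The role of the pole of the interior scattering coefficients is explained in \cite{KSR19,KVdM24}. Exterior quasi-modes and the associated resonances were constructed in \cite{HS14,Gan14,Gan17}. Above the Hawking--Reall bound there can be growing modes \cite{Dol17}, and we do not consider that range.

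Polynomial resolvent bounds outside a small set of frequencies are known for fixed scatterers \cite{LSW21}. They do not apply here, because the frequency $\omega_-m$ is imposed by the geometry and cannot be moved independently of it. Removing small divisors by following eigenvalues along a parameter is a classical device, see for instance \cite{CW93}. The estimate near the event horizon in Section~\ref{sec:AB} is a separated form of the red-shift estimate of \cite{DR13,War15}.

\subsection*{Measure vs category}
Together with \cite{Keh22}, our result shows that the answer to the linear $C^0$ problem does depend on the meaning of ``generic''. We also show that each line $a=\mathrm{const}$ contains a residual set of parameters with an unbounded solution. This uses Kehle's mechanism, and we include it because it determines the dimension of the exceptional set. All our statements concern the linear scalar equation. We make no claim about the Einstein equations.

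\subsection*{Organization of the paper}
Section~\ref{sec:main} gives the setting and the main results. Section~\ref{sec:forced} introduces forced waves and non-resonant parameters. In Section~\ref{sec:class} the Schr\"odinger analogy leads to three cases, which are treated in Sections~\ref{sec:AB} and~\ref{sec:C}. Section~\ref{sec:int} follows a wave from the event horizon to the Cauchy horizon and completes the proof of Theorem~\ref{th:A}. Section~\ref{sec:blow} constructs unbounded solutions. Two lemmas on differential equations are gathered in the appendix.

\subsection*{Notation}
We write $\N=\{0,1,\dots\}$, $\jm=(1+m^2)^{1/2}$ and $\jo=(1+\omega^2+m^2)^{1/2}$. A norm without index is an $L^2$ norm. Positive constants $c,C$ may change from line to line, and do not depend on $m$, $\omega$ or the angular eigenvalue. The symbol $\epsilon_m$ stands for a sequence which is $O(\jm^{-N})$ for every $N$.

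\section{Problem setting and main results}\label{sec:main}

\subsection{Kerr--AdS black holes}
We normalize $\Lambda=-3$ and set
\begin{gather*}
\Delta=(r^2+a^2)(1+r^2)-2Mr,\qquad \Sigma=r^2+a^2\cos^2\theta,\\
\Delta_\theta=1-a^2\cos^2\theta,\qquad \Xi=1-a^2 .
\end{gather*}
The metric is
\[
g=-\frac{\Delta}{\Sigma}\Big(dt-\frac{a\sin^2\theta}{\Xi}d\vp\Big)^2+\frac{\Sigma}{\Delta}dr^2+\frac{\Sigma}{\Delta_\theta}d\theta^2
+\frac{\Delta_\theta\sin^2\theta}{\Sigma}\Big(a\,dt-\frac{r^2+a^2}{\Xi}d\vp\Big)^2 .
\]

\begin{assumption}
The parameters belong to
\[
\Pc=\big\{(M,a):\ 0<a<1,\ \ 2M>\sqrt a\,(1+a)^2\big\}.
\]
\end{assumption}

The last inequality means that $\Delta(\sqrt a)<0$. As $\Delta$ is strictly convex and $\Delta(0)>0$, it has two simple real roots, with
\begin{equation}\label{eq:HR}
0<r_-<\sqrt a<r_+ .
\end{equation}
The set $\Pc$ is the whole rotating subextremal range below the Hawking--Reall bound $r_+^2>a$ of \cite{HR99}. Indeed, $r\Delta'-\Delta=3r^4+(1+a^2)r^2-a^2$ is negative at $r_-$, so that $r_-<a<\sqrt a$ always holds.

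\begin{notation}
We put $z=1/r$, $z_\pm=1/r_\pm$, $x=\cos\theta$, and
\begin{gather*}
D(z)=z^4\Delta(1/z)=1+(1+a^2)z^2-2Mz^3+a^2z^4,\\
G(x)=(1-x^2)(1-a^2x^2),\qquad \omega_\pm=\frac{a\Xi}{r_\pm^2+a^2}.
\end{gather*}
The conformal boundary is $z=0$. In the exterior $0<z<z_+$ we have $D>0$, and in the interior $z_+<z<z_-$ we have $D<0$. In each of these regions choose primitives
\[
\frac{dr_*}{dz}=-\frac{1+a^2z^2}{D},\qquad \frac{d\vp_*}{dz}=-\frac{a\Xi z^2}{D},
\]
and set $v=t+r_*$ and $\tp=\vp+\vp_*$. In the interior we also use
\[
u=r_*-t,\qquad \vp_-=\vp-\omega_-t,\qquad \eta=\vp_*-\omega_-r_*,\qquad d=z_--z .
\]
The function $\eta$ is smooth at $z_-$, and we normalize it by $\eta(z_-)=0$.
\end{notation}

The coordinates $(v,z,\theta,\tp)$ are regular across the future event horizon $z=z_+$. The spacetime contains a second exterior region. In the interior, the isometry $(t,\vp)\mapsto(-t,-\vp)$ exchanges $u$ and $v$, and its extension exchanges the two exteriors. The Cauchy horizon is $\{u=+\infty\}\cup\{v=+\infty\}$, and $(\theta,\vp_-)$ are regular angles on it.

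\subsection{The conformal wave equation}
Throughout the paper, a \emph{solution} means a solution of
\begin{equation}\label{eq:wave}
\Box_g\psi+2\psi=0,\qquad r\psi\to0\ \text{ as } r\to\infty,
\end{equation}
with smooth compactly supported Cauchy data on the two-ended slice $\{t=0\}$. This is the problem studied in \cite{Keh22}. A direct computation gives $\Sigma(\Box_g+2)\psi=zP(\psi/z)$, where in the coordinates $(v,z,x,\tp)$
\begin{equation}\label{eq:P}
P=\partial_zD\partial_z-\partial_zX-X\partial_z+q-\Ac ,
\end{equation}
with $q=2a^2z^2-2Mz$ and
\[
X=(1+a^2z^2)\partial_v+a\Xi z^2\partial_{\tp},\qquad
\Ac=-\partial_xG\partial_x-\frac{\big(a(1-x^2)\partial_v+\Xi\partial_{\tp}\big)^2}{G}-2a^2x^2 .
\]
The operator $P$ has smooth coefficients up to $z=0$. It commutes with $\partial_v$, $\partial_{\tp}$ and $\Ac$.

\subsection{Main results}

\begin{theorem}\label{th:A}
There is a set $\Ec\subset\Pc$ with the following properties.
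\begin{enumerate}
\item[(i)] For every $a\in(0,1)$, the set $\{M:(M,a)\in\Ec\}$ has Hausdorff dimension $0$. The set $\Ec$ has Hausdorff dimension at most $1$, and in particular Lebesgue measure zero.
\item[(ii)] If $(M,a)\in\Pc\setminus\Ec$, every solution $\psi$ is bounded in the whole interior. There are continuous functions $F_1,F_2$ on $[-\infty,+\infty]\times\Sp$ such that
\begin{equation}\label{eq:asy}
\psi=F_1(u,\theta,\vp_-)+F_2(v,\theta,\vp_-)+O\big((r-r_-)^{1/2}\big)
\end{equation}
uniformly as $r\to r_-$. Hence $\psi$ extends continuously to the Cauchy horizon, bifurcation sphere included.
\end{enumerate}
\end{theorem}

This proves the conjecture. The set $\Ec$ is described in Definition~\ref{def:res}. It cannot be taken empty on any line $a=\mathrm{const}$.

\begin{theorem}\label{th:B}
For every $a\in(0,1)$, there is a residual subset of $\{M:(M,a)\in\Pc\}$ on which some solution is unbounded in the interior.
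\end{theorem}

The set of parameters admitting an unbounded solution is thus contained in $\Ec$, and its projection on the $a$-axis is $(0,1)$. Projections do not increase Hausdorff dimension, so we obtain the next statement.

\begin{theorem}\label{th:C}
The set of $(M,a)\in\Pc$ for which some solution is unbounded in the interior has Hausdorff dimension exactly $1$.
\end{theorem}

\section{Forced waves and non-resonant parameters}\label{sec:forced}

\subsection{Forced waves}
Our only input on the dynamics is well-posedness and the known boundedness away from the Cauchy horizon.

\begin{proposition}[\cite{Hol10,Hol12,HW14}]\label{pr:known}
Let $(M,a)\in\Pc$ and let $\psi$ be a solution. Then $\psi/z$ is smooth on $\R_v\times[0,z_-)\times\Sp$ and vanishes at $z=0$. For every $v_0\in\R$ and $z'<z_-$, all its derivatives are bounded on $\{v\ge v_0,\ z\le z'\}$.
\end{proposition}

This is the boundedness theorem obtained from the energy of the Killing field $T_+=\partial_v+\omega_+\partial_{\tp}$, which is timelike in the exterior, together with red-shift commutation and elliptic estimates. No weights are needed at $z=0$, because $P$ is smooth there. The red-shift estimate \cite{DR13} holds on both sides of $z=z_+$. From there to $z=z'$, the variable $z$ is a time function, and finite-time energy estimates apply uniformly in $v$.

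\begin{definition}
A \emph{forced wave} is a function $\Phi\in C^\infty(\R\times[0,z_-)\times\Sp)$ such that:
\begin{enumerate}
\item $\Phi=0$ at $z=0$;
\item for every $z'<z_-$, on $\{z\le z'\}$ all derivatives of $\Phi$ are bounded and $\Phi$ vanishes for sufficiently negative $v$;
\item the source $f=P\Phi$ has compact support in $\R\times[0,z_-)\times\Sp$.
\end{enumerate}
\end{definition}

The operators $\partial_v$, $\partial_{\tp}$ and $\Ac$ map forced waves to forced waves.

\begin{lemma}\label{lem:split}
Let $\psi$ be a solution and $z_0\in(z_+,z_-)$. Then $\psi$ is bounded on $\{z_+<z\le z_0\}$. On $\{z_0\le z<z_-\}$, the function $\psi/z$ is the sum of a forced wave and of the image of a forced wave under $(t,\vp)\mapsto(-t,-\vp)$.
\end{lemma}

\begin{proof}
Proposition~\ref{pr:known}, applied to both exteriors, bounds $\psi$ where $v\ge0$ or $u\ge0$. The rest of $\{z_+<z\le z_0\}$ has compact closure in the spacetime.

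Take a smooth function $\varrho$ with $\varrho(s)=0$ for $s\le-1$ and $\varrho(s)+\varrho(-s)=1$. Take $\sigma\in C^\infty([0,z_-))$ equal to $r_*$ for $z\ge z_0$. Let $\Psi=\varrho(v-\sigma(z))\,\psi/z$. Let $\vartheta(z)$ be a cut-off equal to $1$ near $[0,z_0]$ and to $0$ near $z_-$. Define $\Phi=\Psi$ for $z\le z_0$, and continue it to $z>z_0$ as the solution of $P\Phi=\vartheta P\Psi$. By Proposition~\ref{pr:known}, finite-time estimates and finite speed of propagation, $\Phi$ is a forced wave.

The same construction from the other exterior gives $\tilde\Psi$ and $\tilde\Phi$. For $z\ge z_0$ we have $\Psi+\tilde\Psi=(\varrho(t)+\varrho(-t))\psi/z=\psi/z$, and so $P(\Phi+\tilde\Phi)=0$. Since $\Phi+\tilde\Phi$ and $\psi/z$ have the same Cauchy data at $z_0$, they coincide for $z\ge z_0$.
\end{proof}

\subsection{Non-resonant parameters}
Let $L^2_m\subset L^2(\Sp)$ be the space of functions $S(x)e^{im\tp}$. We denote by $\Phi_m$ the projection of $\Phi$ on it, and set $\wh\Phi_m(\omega)=\int e^{i\omega v}\Phi_m\,dv$. \emph{All frequencies $\omega$ will be real.} The operator $P$ becomes
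\[
P_m(\omega)=\partial_zD\partial_z+2iK\partial_z+iK'+q-\Ac_m(\omega),\qquad
\Ac_m(\omega)=-\partial_xG\partial_x+\frac{H^2}{G}-2a^2x^2,
\]
where
\[
K=\omega(1+a^2z^2)-a\Xi mz^2,\qquad H=a\omega(1-x^2)-\Xi m .
\]
The operator $\Ac_m(\omega)$ is self-adjoint on $L^2_m$. It is the restriction of a fixed elliptic operator on $\Sp$, plus the smooth potential
\[
\frac{a^2\omega^2(1-x^2)-2a\Xi m\omega}{1-a^2x^2}-2a^2x^2 .
\]
Let $\lambda_{m,j}(\omega)$, $j\in\N$, be its eigenvalues in increasing order. Comparison with the Legendre operator and elliptic regularity give
\begin{gather}
\lambda_{m,j}(\omega)\ge\Xi\,j(j+1)-2,\label{eq:weyl}\\
\|S\|_{H^{2k}}\le C_k\big(\|\Ac_m(\omega)^kS\|+\jo^{2k}\|S\|\big),\quad
\|\Ac_m(\omega)^kS\|\le C_k\jo^{2k}\|S\|_{H^{2k}}.\label{eq:ell}
\end{gather}

\begin{definition}\label{def:res}
Let $\Xc=H^1((0,z_+);L^2_m)$. We denote by $B_m(\omega)\in(0,\infty]$ the best constant in
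\[
\|w\|_{\Xc}\le B_m(\omega)\,\|P_m(\omega)w\|_{L^2((0,z_+)\times\Sp)},
\]
for smooth $w\in\Xc$ on $[0,z_+]\times\Sp$ that vanish at $z=0$. The pair $(M,a)$ is \emph{non-resonant} if there are $C$ and $N$ such that
\begin{equation}\label{eq:nonres}
B_m(\omega_-m)\le C\jm^N\qquad\text{for all } m\in\mathbb Z .
\end{equation}
The set of all other pairs in $\Pc$ is denoted by $\Ec$.
\end{definition}

\section{Classification of three frequency regimes by a Schr\"odinger analogy}\label{sec:class}

Expanding in an orthonormal basis of eigenfunctions of $\Ac_m(\omega)$ reduces the estimate of $B_m(\omega)$ to the scalar equations
\begin{equation}\label{eq:L}
Lw\coloneqq(Dw')'+2iKw'+iK'w+(q-\lambda)w=f,\qquad \lambda=\lambda_{m,j}(\omega)\ge-2 .
\end{equation}
The real function $\chi=m\vp_*-\omega r_*$ satisfies $\chi'=K/D$. In terms of $y=e^{i\chi}w$, equation \eqref{eq:L} has the Schr\"odinger form
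\begin{equation}\label{eq:schr}
-(Dy')'+Vy=-e^{i\chi}f,\qquad V=\lambda-q-\frac{K^2}{D}.
\end{equation}
We shall also use two other consequences of \eqref{eq:L}:
\begin{gather}
\big(e^{2i\chi}Dw'\big)'=e^{2i\chi}\big(f+(\lambda-q-iK')w\big),\label{eq:volt}\\
\big(\Im(\bar w\,Dw')+K|w|^2\big)'=\Im(\bar wf).\label{eq:cons}
\end{gather}
If $w$ is smooth on $[0,z_+]$ and $w(0)=0$, the second one integrates to the flux identity
\begin{equation}\label{eq:flux}
(1+a^2z_+^2)(\omega-\omega_+m)\,|w(z_+)|^2=\Im\int_0^{z_+}\bar wf\,dz .
\end{equation}

Two frequencies matter. The flux degenerates at $\omega_+m$, and the interior amplifies $\omega_-m$. At these frequencies,
\begin{equation}\label{eq:KH}
K=\omega(1-r_\pm^2z^2),\qquad H=-\frac{\omega}{a}(r_\pm^2+a^2x^2)\qquad(\omega=\omega_\pm m).
\end{equation}
Dividing \eqref{eq:schr} by $m^2$ gives a semiclassical equation with parameter $1/|m|$. With a large constant $C_1$, fixed in Proposition~\ref{pr:A}, we distinguish three cases.
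\begin{itemize}
\item[\textsc{(a)}] $\omega=\omega_\pm m$ and $\lambda\ge C_1\jm^2$. The angular term dominates.
\item[\textsc{(b)}] $\omega=\omega_+m$. The Hawking--Reall bound makes the Schr\"odinger operator positive.
\item[\textsc{(c)}] $\omega=\omega_-m$, $m\ne0$ and $\lambda\le C_1\jm^2$. Here
\begin{equation}\label{eq:Q}
\begin{gathered}
V=\lambda-\omega^2+\omega^2\,\frac{z^2Q(z)}{D(z)}-q,\\
Q(z)=1+a^2+2r_-^2-2Mz+(a^2-r_-^4)z^2 .
\end{gathered}
\end{equation}
Since $z^2Q=D-(1-r_-^2z^2)^2$, we have $Q(0)>0>Q(z_+)$. Thus $Q$ has exactly one zero $z_t$ in $(0,z_+)$. For $\lambda$ close to $\omega^2$ there is a \emph{half-quadratic well} at $z=0$, then a barrier ending near $z_t$, then a classically allowed region reaching the event horizon. The WGM live in this well.
\end{itemize}

\section{Cases \textsc{(a)} and \textsc{(b)} \ No potential well}\label{sec:AB}

\subsection{Statements}
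In this section and the next, functions of $z$ are defined on $[0,z_+]$. The constants are locally uniform on $\Pc$.

\begin{proposition}\label{pr:A}
Let $\omega=\omega_\pm m$ and $\lambda\ge-2$. If $w$ is smooth, $w(0)=0$ and $Lw=f$, then
\begin{equation}\label{eq:red}
\|w'\|^2+(\lambda+2)\|w\|^2\le C\big(\|f\|^2+\jm^2\|w\|^2\big).
\end{equation}
In particular there is $C_1\ge2\omega_-^2$ such that $\|w\|_{H^1}\le C\|f\|$ whenever $\lambda\ge C_1\jm^2$.
\end{proposition}

\begin{proposition}\label{pr:B}
For all $(M,a)\in\Pc$ and $m\in\mathbb Z$, we have $B_m(\omega_+m)\le C\jm$.
\end{proposition}

\subsection{Proof in case \textsc{(a)}}
We have $|K|+|K'|\le C\jm$. Multiplying \eqref{eq:L} by $\bar w$ and taking real parts gives
\begin{equation}\label{eq:m1}
\int D|w'|^2+(\lambda+2)\|w\|^2\le\|f\|\|w\|+C\jm\|w'\|\|w\|+C\|w\|^2 .
\end{equation}
Let $\vartheta\ge0$ be a nondecreasing cut-off, equal to $1$ near $z_+$ and supported where $D'<0$. Multiplying \eqref{eq:L} by $\vartheta\bar w'$ and taking real parts gives
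\begin{multline*}
\frac12\int\big(\vartheta|D'|+\vartheta'D\big)|w'|^2+\frac{\lambda+2}{2}|w(z_+)|^2\\
=\frac{\lambda+2}{2}\int\vartheta'|w|^2-\Re\int\vartheta\bar w'\big(f-iK'w-(q+2)w\big).
\end{multline*}
Since $\vartheta|D'|+D\ge c$, we add a large multiple of \eqref{eq:m1} and obtain
\[
\|w'\|^2+(\lambda+2)\|w\|^2\le C\|w'\|\big(\|f\|+\jm\|w\|\big)+C\|f\|\|w\|+C\|w\|^2 .
\]
Young's inequality yields \eqref{eq:red}. For $\lambda\ge C_1\jm^2$ with $C_1$ large, the last term of \eqref{eq:red} is absorbed. \qed

\subsection{Proof in case \textsc{(b)}}
Put $s=z/z_+$. Eliminating $M$ by means of $D(z_+)=0$, and using $a^2z_+^4<1$ from \eqref{eq:HR}, we find
\[
D=(1-s)\big(1+s+s^2+(1+a^2)z_+^2s^2-a^2z_+^4s^3\big)\ge1-s^2 .
\]
By \eqref{eq:KH}, $K=\omega(1-s^2)$, so $K^2/D\le\omega^2$. Also $H^2/G\ge\omega^2r_+^4/a^2\ge\omega^2$, so $\lambda\ge\omega^2-2a^2$. Finally $q\le0$ on $[0,z_+]$, because
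\[
2Mz_+-2a^2z_+^2=r_+^2-a^2z_+^2+1+a^2>0 .
\]
Altogether $V\ge-2a^2$.

Here $K/D$ is smooth on $[0,z_+]$, hence so is $y$. The odd extension of $y$ to $-1\le s\le1$ has mean zero. The spectral gap of the Legendre operator gives $\int D|y'|^2dz\ge2r_+^2\|y\|^2$. Testing \eqref{eq:schr} against $y$, we get
\[
2(r_+^2-a^2)\|w\|^2\le\|f\|\|w\|,
\]
and $r_+^2>a>a^2$. Together with \eqref{eq:red}, this proves Proposition~\ref{pr:B}. \qed

\section{Case \textsc{(c)} \ Half-quadratic potential well}\label{sec:C}

\subsection{Statements}
In this section $\omega=\omega_-m$.

\begin{theorem}\label{th:meas}
We have $B_m(\omega_-m)<\infty$ for all $(M,a)\in\Pc$ and $m\in\mathbb Z$. The set $\Ec$ of Definition~\ref{def:res} satisfies assertion \emph{(i)} of Theorem~\ref{th:A}.
\end{theorem}

The case $m=0$ is covered by Proposition~\ref{pr:B}, so we assume $m\neq0$. For $z_b<z_+$, let $\Hc_{m,j}$ be the self-adjoint operator
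\[
\Hc_{m,j}=-\partial_zD\partial_z+V\quad\text{on } (0,z_b),\qquad \lambda=\lambda_{m,j}(\omega_-m),
\]
with Dirichlet conditions at both ends. Let $\mu_{m,j,n}(M,a)$, $n\in\N$, be its eigenvalues in increasing order.

\begin{lemma}\label{lem:mono}
Let $\Rc\subset\Pc$ be a closed rectangle and let $0<z_b<\min_\Rc z_+$. The following holds on $\Rc$ for $|m|$ large.
\begin{enumerate}
\item[(i)] For all $j,n$ and $M<M'$,
\[
\mu_{m,j,n}(M',a)\le\mu_{m,j,n}(M,a)-cm^2(M'-M).
\]
\item[(ii)] If $j,n\le C_0|m|$, then $\lambda_{m,j}(\omega_-m)$ and $\mu_{m,j,n}$ are Lipschitz functions of $(M,a)$, with constant $Cm^2$, where $C$ depends on $C_0$.
\end{enumerate}
\end{lemma}

By \eqref{eq:KH}, $|K(z_+)|\ge c|m|$, while $D(z_+)=0$. Hence every point of $\Pc$ is interior to a closed rectangle $\Rc$ for which one can choose $z_1<\min_\Rc z_+$ with
\begin{equation}\label{eq:allowed}
W\coloneqq K^2-(\lambda+3)D\ge cm^2\quad\text{on }[z_1,z_+],\qquad -2\le\lambda\le C_1\jm^2 .
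\end{equation}
We fix such $\Rc$ and $z_1$.

\begin{lemma}\label{lem:comp}
Take $z_b=z_1$. Assume that $\lambda=\lambda_{m,j}(\omega_-m)\le C_1\jm^2$ and that $\Hc_{m,j}$ has no eigenvalue in $(-\ve,\ve)$, where $0<\ve\le1$. Then every smooth $w$ with $w(0)=0$ satisfies
\[
\|w\|_{H^1}\le C|m|^5\ve^{-2}\|Lw\| .
\]
\end{lemma}

\subsection{Proof: Monotonicity in the mass}
We prove Lemma~\ref{lem:mono}. Since $\Delta'(r_-)<0$ and $\partial_M\Delta=-2r$, the root $r_-$ has a negative derivative in $M$. Hence $\partial_M\omega_-\ge c>0$ on $\Rc$. We examine the terms of $\Hc_{m,j}$ in turn, at fixed $z$, $x$ and $a$.
\begin{itemize}
\item The coefficient $D$ decreases with $M$, since $\partial_MD=-2z^3$.
\item The quotient $K/m=\omega_-(1+a^2z^2)-a\Xi z^2$ is at least $c$ on $[0,z_b]$, by \eqref{eq:KH}. Its derivative in $M$ is at least $c$. Therefore $\partial_M(K^2/D)\ge cm^2$.
\item The quotient $-H/m=\Xi-a\omega_-(1-x^2)$ is at least $c$, by \eqref{eq:KH}, and is nonincreasing in $M$. So $H^2$ is nonincreasing. By the min--max principle, so is $\lambda_{m,j}(\omega_-m)$.
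\item We have $\partial_M(-q)=2z\le C$.
\end{itemize}
For $|m|$ large, the quadratic form of $\Hc_{m,j}$ therefore decreases at a rate at least $cm^2\|y\|^2$. The min--max principle gives (i).

The form of $\Ac_m(\omega_-m)+3$ is uniformly comparable to
\[
\int(1-x^2)|S'|^2+\frac{m^2}{1-x^2}|S|^2\,dx,
\]
whose eigenvalues are $(|m|+j)(|m|+j+1)$. Its derivatives in $(M,a)$ are bounded by a multiple of the same form. By min--max, $\log(\lambda_{m,j}+3)$ is uniformly Lipschitz, and $\lambda_{m,j}=O(m^2)$ for $j\le C_0|m|$. The same argument applies to $\Hc_{m,j}+C'm^2$ with $C'$ large, compared with $\|y'\|^2+m^2\|y\|^2$. This proves (ii). \qed

\subsection{Proof: From the self-adjoint problem to the open one}
We prove Lemma~\ref{lem:comp}. Let $f=Lw$. On $[z_1,z_+]$ we have \eqref{eq:allowed} and $|W'|\le Cm^2$. The energy $|Dy'|^2+W|y|^2$ tends to $2K(z_+)^2|w(z_+)|^2$ at $z_+$. Lemma~\ref{lem:energy} gives
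\begin{equation}\label{eq:near}
|m||y|+|Dy'|\le C\big(|m||w(z_+)|+\|f\|_{L^1(z_1,z_+)}\big)\quad\text{on }[z_1,z_+).
\end{equation}
In particular $|w|\le C\gamma$ on this interval, where $\gamma=|w(z_+)|+\|f\|$.

The function $\tilde y=y-y(z_1)z/z_1$ belongs to the domain of $\Hc_{m,j}$, and $\|\Hc_{m,j}\tilde y\|\le Cm^2\gamma$. By the spectral theorem, $\|w\|\le Cm^2\ve^{-1}\gamma$. Since $\omega_-\ne\omega_+$, the flux identity \eqref{eq:flux} gives $|w(z_+)|^2\le C\|f\|\|w\|$. Thus
\[
\|w\|\le Cm^2\ve^{-1}\big(\|f\|^{1/2}\|w\|^{1/2}+\|f\|\big),
\]
and so $\|w\|\le Cm^4\ve^{-2}\|f\|$. We conclude by \eqref{eq:red}. \qed

\subsection{Proof of Theorem~\ref{th:meas}}
Fix the parameters and $m$. By \eqref{eq:weyl}, only finitely many $j$ fall outside case \textsc{(a)}. Zero is an eigenvalue of $\Hc_{m,j}$ exactly when the nontrivial solution of $(Dy')'=Vy$, $y(0)=0$, vanishes at $z_1$. Its zeros are isolated, so a slight increase of $z_1$ avoids this for all these $j$. Lemma~\ref{lem:comp} and Proposition~\ref{pr:A} then give $B_m(\omega_-m)<\infty$.

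For the dimension bounds it suffices to consider $\Ec\cap\Rc$, with $z_b=z_1$ fixed. If $\lambda_{m,j}\le C_1\jm^2$ and $|\mu_{m,j,n}|\le1$, then $j,n\le C_0|m|$. This follows from \eqref{eq:weyl} and from $\mu_{m,j,n}\ge cn^2-Cm^2$. Put
\[
E_{m,N}=\bigcup_{j,n\le C_0|m|}\big\{(M,a)\in\Rc:\ |\mu_{m,j,n}(M,a)|\le|m|^{-N}\big\}.
\]
Suppose that for some $N$ a pair belongs to $E_{m,N}$ for only finitely many $m$. Then $B_m(\omega_-m)\le C|m|^{5+2N}$ for large $|m|$, and the remaining constants are finite, so the pair is non-resonant. Hence, for every $N\ge 1$,
\[
\Ec\cap\Rc\subset\limsup_{|m|\to\infty}E_{m,N}.
\]

By Lemma~\ref{lem:mono}(i), the intersection of $E_{m,N}$ with a line $a=\mathrm{const}$ is covered by $Cm^2$ intervals of length $|m|^{-N}$. The series $\sum m^2|m|^{-Ns}$ converges when $s>3/N$. So the intersection of $\Ec\cap\Rc$ with this line has dimension at most $3/N$.

Next cut $\Rc$ into strips $|a-a_0|\le|m|^{-N}$. If $|\mu_{m,j,n}(M,a)|\le|m|^{-N}$ at a point of such a strip, then $|\mu_{m,j,n}(M,a_0)|\le Cm^2|m|^{-N}$ by Lemma~\ref{lem:mono}(ii). By (i), this confines $M$ to an interval of length $C|m|^{-N}$. Thus $E_{m,N}$ is covered by $C|m|^{2+N}$ squares of side $|m|^{-N}$, and $\Ec\cap\Rc$ has dimension at most $1+3/N$. Letting $N\to\infty$ ends the proof. \qed

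\section{From the event horizon to the Cauchy horizon}\label{sec:int}

\subsection{Statement}

\begin{theorem}\label{th:int}
Let $\Phi$ be a forced wave. Assume that the bound \eqref{eq:nonres} holds for all $m$ such that $\Phi_m\ne0$. Then $\Phi$ has an expansion of the form \eqref{eq:asy}.
\end{theorem}

By Theorem~\ref{th:meas}, the assumption is automatic when $\Phi$ has a single azimuthal mode. In the proof we only consider those $m$ for which $\Phi_m\ne0$. We may assume $N\ge1$, and we set
\[
f=P\Phi,\qquad \Gamma=\Phi|_{z=z_+},\qquad \tau=\omega-\omega_-m .
\]
The function $\wh f_m(\omega)$ and all its derivatives decay faster than any power of $\jo$.

For $\omega,\omega'$ within distance $1$ of $\omega_\pm m$, we have
\begin{equation}\label{eq:pert}
\|(P_m(\omega)-P_m(\omega'))w\|\le C\jm\,|\omega-\omega'|\,\|w\|_\Xc .
\end{equation}
By Proposition~\ref{pr:B} and \eqref{eq:nonres}, it follows that $B_m(\omega)\le C\jm^N$ on the windows
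\[
J_m^\pm=\{|\omega-\omega_\pm m|<\delta_m\},\qquad \delta_m=c\jm^{-N-1}.
\]

\subsection{Proof: The trace on the event horizon}

\begin{lemma}\label{lem:hor}
The trace $\Gamma$ belongs to $H^k(\R\times\Sp)$ for every $k$. On $J_m^\pm$, $\wh\Phi_m$ is a Lipschitz function with values in $\Xc$, which vanishes at $z=0$ and solves $P_m(\omega)\wh\Phi_m=\wh f_m$. For every $k$ and every $\omega\in J_m^-$,
\begin{equation}\label{eq:holder}
\|\wh\Gamma_m(\omega)\|_{H^k}\le\epsilon_m,\qquad
\|\wh\Gamma_m(\omega)-\wh\Gamma_m(\omega_-m)\|_{H^k}\le\epsilon_m|\tau|^{1/2}.
\end{equation}
\end{lemma}

\begin{proof}
For $0<\ve\le1$ let $\Phi^\ve=e^{-\ve v}\Phi$ and $f^\ve=P\Phi^\ve$. On each set $\{z\le z'\}$ with $z'<z_-$, the function $\Phi^\ve$ is of Schwartz class in $v$. Moreover $f^\ve-e^{-\ve v}f$ is the product of $\ve e^{-\ve v}$ with a function which vanishes for $v\le v_0$ and has uniformly bounded derivatives. Hence
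\begin{equation}\label{eq:feps}
f^\ve \text{ is bounded in } L^1,\qquad f^\ve\to f \text{ in every } H^k\quad\text{on }\{z\le z'\}.
\end{equation}

Apply \eqref{eq:flux} to the components of $\wh\Phi^\ve_m(\omega)$, multiply by $\omega-\omega_+m$, then sum and integrate. Plancherel's formula gives
\[
\|T_+\Phi^\ve|_{z=z_+}\|^2\le\|f^\ve\|_{L^1(z\le z_+)}\,\|T_+\Phi^\ve\|_{L^\infty(z\le z_+)}\le C .
\]
By Fatou's lemma, $T_+\Gamma\in L^2(\R\times\Sp)$.

For $\omega\in J_m^\pm$ we have $\|\wh\Phi_m^\ve(\omega)\|_\Xc\le C\jm^N\|\wh f_m^\ve(\omega)\|$, and the same holds for $\Phi^\ve-\Phi^{\ve'}$. So $\wh\Phi^\ve_m$ converges in $L^2(J_m^\pm;\Xc)$. The limit is $\wh\Phi_m$, because $\Phi^\ve\to\Phi$ as tempered distributions. By \eqref{eq:pert},
\begin{multline*}
\|\wh\Phi^\ve_m(\omega)-\wh\Phi^\ve_m(\omega')\|_\Xc\\
\le C\jm^N\|\wh f^\ve_m(\omega)-\wh f^\ve_m(\omega')\|+C\jm^{2N+1}|\omega-\omega'|\,\|\wh f^\ve_m(\omega')\| .
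\end{multline*}
We pass to the limit almost everywhere along a subsequence. This shows that $\wh\Phi_m$ is Lipschitz on $J^\pm_m$, with supremum and Lipschitz constant at most $\epsilon_m$. The equation and the boundary condition pass to the limit. Taking the trace at $z_+$, the same bounds hold for $\wh\Gamma_m$ in $L^2(\Sp)$.

Outside $J_m^+$ we have $\|\wh\Gamma_m(\omega)\|\le\delta_m^{-1}\|\wh{(T_+\Gamma)}_m(\omega)\|$. All of the above applies to the forced waves $\partial_v^i\partial_{\tp}^l\Ac^k\Phi$. With \eqref{eq:ell}, this gives $\Gamma\in H^k$ for all $k$, and the first bound in \eqref{eq:holder}. The second bound follows by interpolation between the first one in $H^{2k}$ and the Lipschitz bound in $L^2$.
\end{proof}

\subsection{Proof: Propagation in the interior}
Put $\ell(z)=1+|\log d|$. We apply Lemma~\ref{lem:int} to each component along the eigenfunctions of $\Ac_m(\omega)$, and sum by means of \eqref{eq:weyl} and \eqref{eq:ell}. Let $F$ be continuous on $[z_+,z_-)$ with values in $C^\infty(\Sp)\cap L^2_m$. Then the equation $P_m(\omega)w=F$ has a unique solution which is $C^1$ up to $z_+$ and has a prescribed smooth value there. For every $k$ there is $k'$ such that
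\begin{equation}\label{eq:tame}
\frac{\|w(z)\|_{H^k}}{\ell(z)}+d\,\|w'(z)\|_{H^k}\le C\jo^{k'}\Big(\|w(z_+)\|_{H^{k'}}+\sup_{[z_+,z]}\|F\|_{H^{k'}}\Big).
\end{equation}

Let $w_m(\omega,z)$ be the solution with source $\wh f_m(\omega)$ and value $\wh\Gamma_m(\omega)$ at $z_+$. Apply \eqref{eq:tame} to $\wh\Phi^\ve_m-w_m$. By \eqref{eq:feps}, and since $e^{-\ve v}\Gamma\to\Gamma$ in every $H^k$, this difference tends to $0$ in $L^2(d\omega)$ for each $z$. Therefore $\wh\Phi_m=w_m$ in the interior.

Define
\[
\Theta_{m,k}(\omega)=\jo^k\Big(\|\wh\Gamma_m(\omega)\|_{H^k}+\sup_z\|\wh f_m(\omega)\|_{H^k}\Big).
\]
By Lemma~\ref{lem:hor} and the Cauchy--Schwarz inequality, $\sum_m\int\Theta_{m,k}\,d\omega<\infty$ for every $k$. We write $O(\Theta)$ for a quantity whose $H^k$ norm is at most $C_k\Theta_{m,k'}(\omega)$, for every $k$ and some $k'=k'(k)$.

By \eqref{eq:volt},
\[
e^{2i\chi}Dw_m'=\int_{z_+}^ze^{2i\chi}Z_m\,dz,\qquad Z_m=\wh f_m+\big(\Ac_m(\omega)-q-iK'\big)w_m=\ell\,O(\Theta).
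\]
In the interior $\chi=-\tau r_*+m\eta$, with $\eta=O(d)$ near $z_-$. Set
\begin{equation}\label{eq:beta}
\beta_m(\omega)=-\frac1{1+a^2z_-^2}\int_{z_+}^{z_-}e^{2i\chi}Z_m\,dz=O(\Theta).
\end{equation}
Then, for $r_*\ge0$,
\begin{equation}\label{eq:dw}
\partial_{r_*}w_m=-\frac{Dw_m'}{1+a^2z^2}=e^{2i\tau r_*}\beta_m+d^{1/2}O(\Theta).
\end{equation}
The distance $d$ is comparable to $e^{-\kappa r_*}$ for some $\kappa>0$. Integrating from $r_*=0$, we obtain
\begin{equation}\label{eq:w}
w_m=\alpha_m+\beta_m\,\frac{e^{2i\tau r_*}-1}{2i\tau}+d^{1/2}O(\Theta),\qquad \alpha_m(\omega)=O(\Theta).
\end{equation}
At $\tau=0$ the quotient is understood as $r_*$.

We now show that $\beta_m$ is H\"older continuous at $\omega_0=\omega_-m$. For $\omega\in J_m^-$, the difference $w_m(\omega)-w_m(\omega_0)$ solves the equation at frequency $\omega_0$ with source
\[
\wh f_m(\omega)-\wh f_m(\omega_0)+\big(P_m(\omega_0)-P_m(\omega)\big)w_m(\omega).
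\]
By \eqref{eq:tame} and \eqref{eq:holder}, this source is at most $\epsilon_m|\tau|/d$ in each $H^k$. So the difference is at most $\epsilon_m|\tau|^{1/2}\ell/d$. It is also at most $\epsilon_m\ell$. The geometric mean of the two bounds is $\epsilon_m|\tau|^{1/4}\ell\,d^{-1/2}$, which is integrable in $z$. The phase in \eqref{eq:beta} changes by at most $2|\tau r_*|$, and $|r_*|\ell$ is integrable as well. Hence, for every $k$,
\begin{equation}\label{eq:bhol}
\|\beta_m(\omega_0)\|_{H^k}\le\epsilon_m,\qquad
\|\beta_m(\omega)-\beta_m(\omega_0)\|_{H^k}\le\epsilon_m|\tau|^{1/4}\quad\text{on }J_m^- .
\end{equation}

\subsection{Proof of Theorems~\ref{th:int} and~\ref{th:A}}
With $\operatorname{Si}(s)=\int_0^s\xi^{-1}\sin\xi\,d\xi$, define
\begin{align*}
A_m(s)&=\frac1{2\pi}\int e^{-i\tau s}\alpha_m(\omega)\,d\omega,\\
R_m(s)&=\frac1{2\pi}\int e^{-i\tau s}\,\frac{\beta_m(\omega)-\beta_m(\omega_0)\mathbf 1_{|\tau|<\delta_m}}{2i\tau}\,d\omega-\frac{\beta_m(\omega_0)}{2\pi}\operatorname{Si}(\delta_ms).
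\end{align*}
By \eqref{eq:bhol} and the polynomial bound on $\delta_m^{-1}$, both integrands belong to $L^1(d\omega;H^k)$, with norms that are summable in $m$. The sine integral is bounded and has limits $\pm\pi/2$. By the Riemann--Lebesgue lemma and the Sobolev embedding, the series $A=\sum A_m$ and $R=\sum R_m$ converge in $C([-\infty,+\infty];C^1(\Sp))$. We have $A_m(\pm\infty)=0$ and $R_m(\pm\infty)=\mp\beta_m(\omega_0)/4$.

Insert \eqref{eq:w} in the Fourier inversion formula and use $2r_*-v=u$. This gives
\[
\Phi=\big(A(v)+R(-u)-R(v)\big)(\theta,\tp-\omega_-v)+O(d^{1/2})
\]
uniformly for $r_*\ge0$. Since $\tp-\omega_-v=\vp_-+\eta=\vp_-+O(d)$, Theorem~\ref{th:int} follows. We record for later use that
\begin{equation}\label{eq:limit}
\|\Phi_m\|_{L^2(\Sp)}\longrightarrow\tfrac12\|\beta_m(\omega_-m)\|\qquad\text{as } u,v\to+\infty .
\end{equation}

Assertion (i) of Theorem~\ref{th:A} is contained in Theorem~\ref{th:meas}. Assertion (ii) follows from Lemma~\ref{lem:split} and Theorem~\ref{th:int}, because the form of \eqref{eq:asy} is preserved by $(t,\vp)\mapsto(-t,-\vp)$ and by multiplication by $z$. \qed

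\section{Resonance between whispering gallery modes and the Cauchy horizon}\label{sec:blow}

\subsection{Tuning the fundamental mode}
Fix $a$. It suffices to prove Theorem~\ref{th:B} on a small open interval $I$ of masses. We may assume that $I\times\{a\}$ lies in a rectangle where \eqref{eq:allowed} holds. Since $C_1\ge2\omega_-^2$, we then have $z_t<z_1$. We also fix a nonzero smooth function $\vartheta\ge0$ with compact support in $(0,z_t/2)$ for all $M\in I$.

For $m>0$, $\omega=\omega_-m$ and $\lambda=\lambda_{m,j}(\omega)$, let $y_0$ be a nontrivial real solution of $(Dy_0')'=Vy_0$ with $y_0(0)=0$. The quantity
\[
T_{m,j}(M)=\frac{\big|\int\vartheta\,y_0\,dz\big|}{|y_0(z_1)|+|y_0'(z_1)|}
\]
is continuous in $M$.

\begin{lemma}\label{lem:tune}
For every $N$, the set
\[
O_N=\big\{M\in I:\ \lambda_{m,j}<2\omega^2\text{ and }T_{m,j}(M)>e^{\sqrt m}\text{ for some } m>N,\ j\in\N\big\}
\]
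is open and dense in $I$.
\end{lemma}

\begin{proof}
Openness is clear. Let $M_0\in I$, and let $z_t$ denote the zero of $Q$ at this mass. Fix a nonzero $\zeta\in C_c^\infty(0,1)$.

\emph{The angular index.} By \eqref{eq:KH} and \eqref{eq:HR}, the function $H^2/(\omega^2G)$ does not depend on $m$, equals $r_-^4/a^2<1$ at $x=0$, and tends to $+\infty$ as $x\to1$. It takes the value $1$ at some $x_0\in(0,1)$. The function $S=\zeta(\sqrt m(x-x_0))$ satisfies $\|(\Ac_m(\omega)-\omega^2)S\|\le Cm^{3/2}\|S\|$. So there is $j=j(m)\le Cm$ with $\lambda_{m,j}=\omega^2+O(m^{3/2})$ at $M_0$.

\emph{The mass.} Let $0<\ve<\min(z_t/4,z_1-z_t)$ and take $z_b=z_t-\ve$. At $M_0$, formula \eqref{eq:Q} gives $\mu_{m,j,0}\ge-Cm^{3/2}$. The test function $\zeta(\sqrt m\,z)$, which has the boundary layer scale of a half-quadratic well, gives $\mu_{m,j,0}\le Cm^{3/2}$. By Lemma~\ref{lem:mono}, $\mu_{m,j,0}$ vanishes at some $M_m=M_0+O(m^{-1/2})$, and $\lambda_{m,j}=\omega^2+O(m^{3/2})$ still holds there. Thus at $M_m$ the potential $V/m^2$ converges, uniformly on $[0,z_1]$, to the function $\omega_-^2z^2Q/D$ associated with $M_0$.

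\emph{The size of $y_0$.} At $M_m$, the function $y_0$ is the ground state on $(0,z_b)$. Normalize it by $y_0'(z_b)=-1$, so that it is positive on this interval. For large $m$ we have $V>0$ on $[\min\operatorname{supp}\vartheta,z_b]$. There, $y_0$ and $-Dy_0'$ increase as $z$ decreases, and in particular $y_0(2z_t/3)\ge c$. On $[z_t/2,2z_t/3]$ we have $V\ge cm^2$. Comparison with a hyperbolic cosine in the variable $\int dz/D$ gives
\[
y_0\ge c\,e^{cm}\quad\text{on }\operatorname{supp}\vartheta,
\]
with $c$ independent of $\ve$.

Between $z_b$ and $z_t+\ve$, Gronwall's lemma shows that $|y_0|+|y_0'|/m$ grows at most by a factor $Ce^{C\ve m}$, with $C$ independent of $\ve$. Between $z_t+\ve$ and $z_1$ we have $W\ge c_\ve m^2$ and $|W'|\le Cm^2$, so Lemma~\ref{lem:energy} gives a bounded factor. For $\ve$ small and $m$ large, we conclude that $T_{m,j}(M_m)\ge e^{cm/2}$. Hence $M_m\in O_N$ for large $m$, and $M_m\to M_0$.
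\end{proof}

\subsection{Proof of Theorem~\ref{th:B}}
Let $M$ belong to the residual set $\bigcap_NO_N$. There is an infinite set $\mathcal M$ of positive integers $m$, each with an index $j$, such that $\lambda_{m,j}<2\omega^2$ and $T_{m,j}>e^{\sqrt m}$. Let $S_m(x)e^{im\tp}$ be the corresponding normalized eigenfunctions. In one exterior region, put
\[
f=\varrho(t)\,\vartheta(z)\sum_{m\in\mathcal M}e^{-\sqrt m/2}\,S_m(x)\,e^{im(\vp-\omega_-t)},
\]
where $\varrho\in C_c^\infty(-t_0,0)$ and $\int\varrho=1$. By \eqref{eq:ell}, $f$ is smooth.

Let $\Phi$ be the forward solution of $P\Phi=f$ with the Dirichlet condition. If $t_0$ is small, finite speed of propagation shows that $\Phi$ has compactly supported data at $t=0$. So $z\Phi$ coincides with a solution in the future of $\{t=0\}$. By Proposition~\ref{pr:known}, $\Phi$ is a forced wave. The results of Section~\ref{sec:int} apply to each $\Phi_m$ separately.

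Fix $m\in\mathcal M$. Let $w(z)$, $\alpha$ and $\beta$ be the components along $S_me^{im\tp}$ of $\wh\Phi_m$, $\alpha_m$ and $\beta_m$ at the frequency $\omega_-m$. By Lemma~\ref{lem:hor},
\[
w\in H^1(0,z_+),\qquad w(0)=0,\qquad Lw=e^{-\sqrt m/2}e^{-i\chi}\vartheta .
\]
By \eqref{eq:volt}, $e^{2i\chi}Dw'$ has a limit at $z_+$, which is zero because $w'\in L^2$. So \eqref{eq:near} holds for $y=e^{i\chi}w$, with no source term. Green's formula on $(0,z_1)$ gives
\[
e^{-\sqrt m/2}\Big|\int\vartheta y_0\Big|=\big|D(y_0y'-y_0'y)\big|(z_1)\le Cm\,|w(z_+)|\big(|y_0(z_1)|+|y_0'(z_1)|\big).
\]
Therefore $|w(z_+)|\ge c\,m^{-1}e^{\sqrt m/2}$.

In the interior the source vanishes. The derivation of \eqref{eq:w}, carried out for this one component with Lemma~\ref{lem:int}, gives $|\alpha|\le Cm^C|w(z_+)|$. By \eqref{eq:cons}, the quantity $\Im(\bar wDw')+K|w|^2$ is constant. We evaluate it at $z_+$, and at $z_-$ by means of \eqref{eq:dw}, \eqref{eq:w} and $K=O(md)$. This yields
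\[
K(z_+)\,|w(z_+)|^2=-(1+a^2z_-^2)\,\Im(\bar\alpha\beta).
\]
Hence $|\beta|\ge c\,m^{-C}|w(z_+)|$, which tends to infinity along $\mathcal M$. By \eqref{eq:limit}, $\Phi$ is unbounded in the interior. \qed

\appendix
\renewcommand\thetheorem{\thesection.\arabic{theorem}}
\section{Technical lemmas}

\subsection{Energy in a classically allowed region}

\begin{lemma}\label{lem:energy}
Let $y$ solve \eqref{eq:schr} on an interval $I\subset[0,z_-)$ where $D\ne0$ and $W=K^2-(\lambda+3)D>0$. Put $E=|Dy'|^2+W|y|^2$. Then, for $z,z'\in I$,
\[
\sqrt{E(z)}\le\exp\Big(\frac12\int_I\Big(\frac{|W'|}{W}+\frac{|q+3|}{\sqrt W}\Big)\Big)\Big(\sqrt{E(z')}+\int_I|f|\Big).
\]
\end{lemma}

\begin{proof}
The equation reads $(Dy')'+(W/D)y=e^{i\chi}f-(q+3)y$. Hence
\[
E'=W'|y|^2+2\Re\big(D\bar y'\,(e^{i\chi}f-(q+3)y)\big).
\]
We use $2|Dy'||y|\le E/\sqrt W$ and apply Gronwall's lemma.
\end{proof}

\subsection{The radial equation in the interior}

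\begin{lemma}\label{lem:int}
Let $\omega\in\R$, $m\in\mathbb Z$, $\lambda\ge-2$, and put $\nu=2+|\omega|+|m|+|\lambda|$. Let $f$ be continuous on $[z_+,z_-)$. For every prescribed value $w(z_+)$, the equation $Lw=f$ has a unique solution in $C^1([z_+,z_-))\cap C^2((z_+,z_-))$. It satisfies
\[
\frac{|w(z)|}{1+|\log d|}+d\,|w'(z)|\le C\nu^C\Big(|w(z_+)|+\sup_{[z_+,z]}|f|\Big).
\]
\end{lemma}

\begin{proof}
By \eqref{eq:volt}, the equation in this class is equivalent to
\begin{equation}\label{eq:volt2}
w'=D^{-1}e^{-2i\chi}\int_{z_+}^ze^{2i\chi}\big(f+(\lambda-q-iK')w\big)\,dz .
\end{equation}
We have $|\lambda-q-iK'|\le C\nu$. Let $\delta=c/\nu$ with $c$ small, and let $F=\sup_{[z_+,z]}|f|$. We cross three intervals, stopping when we reach $z$.

\emph{On $[z_+,z_++\delta]$.} Here $e^{2i\chi}$ is the product of a smooth function and an imaginary power of $z-z_+$. The right side of \eqref{eq:volt2} is therefore continuous up to $z_+$ when $w$ is continuous, and it is at most $C(F+\nu\sup|w|)$. The integrated equation is a contraction. This gives existence, uniqueness, and
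\[
|w|+\nu^{-1}|w'|\le C\big(|w(z_+)|+F\big).
\]
The solution extends to $(z_+,z_-)$, where the equation is regular.

\emph{On $[z_++\delta,z_--\delta]$.} Since $D<0$ and $\lambda+3\ge1$, we have $c/\nu\le|D|\le W\le C\nu^2$. The function $W$ is a polynomial of degree at most $4$ in $z$, so it has at most four intervals of monotonicity. It follows that $\int|W'|/W\le C\log\nu$. Moreover $\int W^{-1/2}\le\int|D|^{-1/2}\le C$. Lemma~\ref{lem:energy} gives $|w|+|w'|\le C\nu^C(|w(z_+)|+F)$.

\emph{On $[z_2,z]$, where $z_2=z_--\delta$.} Let $Y$ be the supremum of $|Dw'|$ on this interval. Then $|w|\le|w(z_2)|+CY\log(\delta/d)$. The integral of $\log(\delta/d)$ over $(z_2,z_-)$ equals $\delta$. So \eqref{eq:volt} gives
\[
Y\le|Dw'(z_2)|+\delta F+C\nu\delta\,\big(|w(z_2)|+Y\big).
\]
For $c$ small the last term is absorbed, and the lemma follows.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BDM} S.~Balac, M.~Dauge, Z.~Moitier, \emph{Asymptotics for 2D whispering gallery modes in optical micro-disks with radially varying index}, IMA J. Appl. Math. 86 (2021); arXiv:2003.14315.

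\bibitem{CW93} W.~Craig, C.~E.~Wayne, \emph{Newton's method and periodic solutions of nonlinear wave equations}, Comm. Pure Appl. Math. 46 (1993).

\bibitem{DL17} M.~Dafermos, J.~Luk, \emph{The interior of dynamical vacuum black holes I: The $C^0$-stability of the Kerr Cauchy horizon}, arXiv:1710.01722.

\bibitem{DR13} M.~Dafermos, I.~Rodnianski, \emph{Lectures on black holes and linear waves}, Clay Math. Proc. 17 (2013).

\bibitem{Dol17} D.~Dold, \emph{Unstable mode solutions to the Klein--Gordon equation in Kerr-anti-de Sitter spacetimes}, Comm. Math. Phys. 350 (2017); arXiv:1509.04971.

\bibitem{Fra20} A.~Franzen, \emph{Boundedness of massless scalar waves on Kerr interior backgrounds}, Ann. Henri Poincar\'e 21 (2020).

\bibitem{Gan14} O.~Gannot, \emph{Quasinormal modes for Schwarzschild--AdS black holes: exponential convergence to the real axis}, Comm. Math. Phys. 330 (2014).

\bibitem{Gan17} O.~Gannot, \emph{Existence of quasinormal modes for Kerr--AdS black holes}, Ann. Henri Poincar\'e 18 (2017).

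\bibitem{HR99} S.~W.~Hawking, H.~S.~Reall, \emph{Charged and rotating AdS black holes and their CFT duals}, Phys. Rev. D 61, 024014.

\bibitem{Hin17} P.~Hintz, \emph{Boundedness and decay of scalar waves at the Cauchy horizon of the Kerr spacetime}, Comment. Math. Helv. 92 (2017).

\bibitem{HV17} P.~Hintz, A.~Vasy, \emph{Analysis of linear waves near the Cauchy horizon of cosmological black holes}, J. Math. Phys. 58 (2017).

\bibitem{Hol10} G.~Holzegel, \emph{On the massive wave equation on slowly rotating Kerr-AdS spacetimes}, Comm. Math. Phys. 294 (2010).

\bibitem{Hol12} G.~Holzegel, \emph{Well-posedness for the massive wave equation on asymptotically anti-de Sitter spacetimes}, J. Hyperbolic Differ. Equ. 9 (2012).

\bibitem{HS13} G.~Holzegel, J.~Smulevici, \emph{Decay properties of Klein--Gordon fields on Kerr-AdS spacetimes}, Comm. Pure Appl. Math. 66 (2013).

\bibitem{HS14} G.~Holzegel, J.~Smulevici, \emph{Quasimodes and a lower bound on the uniform energy decay rate for Kerr-AdS spacetimes}, Anal. PDE 7 (2014).

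\bibitem{HW14} G.~Holzegel, C.~Warnick, \emph{Boundedness and growth for the massive wave equation on asymptotically anti-de Sitter black holes}, J. Funct. Anal. 266 (2014).

\bibitem{Keh20} C.~Kehle, \emph{Uniform boundedness and continuity at the Cauchy horizon for linear waves on Reissner--Nordstr\"om--AdS black holes}, Comm. Math. Phys. 376 (2020).

\bibitem{Keh22} C.~Kehle, \emph{Diophantine approximation as Cosmic Censor for Kerr--AdS black holes}, Invent. Math. 227 (2022).

\bibitem{KSR19} C.~Kehle, Y.~Shlapentokh-Rothman, \emph{A scattering theory for linear waves on the interior of Reissner--Nordstr\"om black holes}, Ann. Henri Poincar\'e 20 (2019).

\bibitem{KVdM24} C.~Kehle, M.~Van de Moortel, \emph{Strong cosmic censorship in the presence of matter: the decisive effect of horizon oscillations on the black hole interior geometry}, Anal. PDE 17 (2024).

\bibitem{LSW21} D.~Lafontaine, E.~A.~Spence, J.~Wunsch, \emph{For most frequencies, strong trapping has a weak effect in frequency-domain scattering}, Comm. Pure Appl. Math. 74 (2021).

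\bibitem{Ste99} P.~Stefanov, \emph{Quasimodes and resonances: sharp lower bounds}, Duke Math. J. 99 (1999).

\bibitem{TZ98} S.-H.~Tang, M.~Zworski, \emph{From quasimodes to resonances}, Math. Res. Lett. 5 (1998).

\bibitem{War15} C.~Warnick, \emph{On quasinormal modes of asymptotically anti-de Sitter black holes}, Comm. Math. Phys. 333 (2015).

\end{thebibliography}

\end{document}
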